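# Intermediate hyperbolicity: finite automorphism groups without general type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Etesse proved that a compact complex $n$-fold which is $(n-1)$-analytically hyperbolic everywhere has finite automorphism group. We show that hyperbolicity is needed only outside a closed set of zero $(2n-2)$-dimensional measure. For projective or Kähler manifolds it is needed only outside a closed polar set, for instance an arbitrary proper analytic subset. We also construct projective manifolds that satisfy this last hypothesis and are birational to abelian varieties. Thus the theorem fails for birational self-maps, and a measure hyperbolic projective manifold need not be of general type.

## 1. Introduction

Let $X$ be a compact connected complex manifold of dimension $n\ge2$ with a Hermitian metric, and let $\mathbb B^\ell\subset\mathbb C^\ell$ be the unit ball. For $1\le \ell\le n$ put
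$$J_\ell(x)=\sup\{\|\wedge^\ell dF(0)\| : F:\mathbb B^\ell\to X \text{ holomorphic},\ F(0)=x\}\in(0,\infty].$$
We use operator norms, so $\|\wedge^kL\|$ is the product of the $k$ largest singular values of $L$. The number $1/J_\ell(x)$ is the infimum of the Kobayashi–Eisenman pseudometric $e_\ell$ over the unit decomposable $\ell$-vectors at $x$.

The manifold $X$ is *$\ell$-analytically hyperbolic modulo* a closed set $\Delta$ if $J_\ell$ is locally bounded on $X\setminus\Delta$. This is equivalent to the definition in [Et]. If $\Delta=\emptyset$ we say *everywhere*. The Kobayashi–Eisenman measure is $J_n^{-2}dV$, and $X$ is *measure hyperbolic* if every nonempty open set has positive measure.

### Previous results

For $\ell=n-1$, the best finiteness results I know are those of Etesse [Et, Theorems 1.3–1.5]. He proved that $\operatorname{Aut}(X)$ is finite if $X$ is $(n-1)$-analytically hyperbolic modulo $\Delta$ and one of the following holds ($\mathcal H^d$ denotes Hausdorff measure).

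1. $\Delta=\emptyset$.
2. $X$ is projective and everywhere $n$-analytically hyperbolic, and $\mathcal H^{2n-3}(\Delta)=0$.
3. $X$ is projective, everywhere $n$-analytically hyperbolic and $n$-Picard hyperbolic, and $\Delta$ is a proper analytic subset.

Under an algebraic analogue of intermediate hyperbolicity, Etesse, Javanpeykar and Rousseau [EJR] proved that even $\operatorname{Bir}(X)$ is finite.

For $\ell=1$ much more is now known. Compact hyperbolic manifolds have ample canonical bundle ([OAI] in the Kähler case, [LSWZ] and [QT] in general). A compact Kähler manifold with nef canonical bundle and $J_1$ finite at one point is of general type [Zh]. These results do not apply to $\ell=n-1$ when $n\ge3$.

### New results

A set is *polar* if it has zero Newtonian capacity in local coordinates. Proper analytic subsets and pluripolar sets are polar.

**Theorem A.** *Let $X$ be a compact connected complex manifold of dimension $n\geq2$ which is $(n-1)$-analytically hyperbolic modulo a closed set $\Delta$. Suppose that either*

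*(i) $\mathcal H^{2n-2}(\Delta)=0$, or*

*(ii) $\Delta$ is polar and $X$ is bimeromorphic to a compact Kähler manifold.*

*Then $\operatorname{Aut}(X)$ is finite.*

Part (i) contains results 1 and 2. It removes both extra hypotheses on $X$ from result 2 and allows a larger $\Delta$. Part (ii) contains result 3, removes both of its auxiliary hyperbolicity hypotheses, and weakens the other two.

The next theorem shows that Theorem A cannot be obtained by proving that $X$ is of general type.

**Theorem B.** *There is an abelian threefold $A$ with the following property. For every $n=3N>20000$ there are a projective manifold $X$, a birational morphism $\mu:X\to A^N$ and a constant $C$ such that*
$$\|\wedge^\ell d(\mu\circ F)(0)\|\le C$$
*for all $20000\le\ell\le n$ and all holomorphic maps $F:\mathbb B^\ell\to X$. In particular, $X$ is $(n-1)$- and $n$-analytically hyperbolic modulo the exceptional locus of $\mu$.*

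The constant $20000$ is not optimized.

**Corollary C.**

*(a) There are measure hyperbolic projective manifolds of Kodaira dimension $0$.*

*(b) In Theorem A(ii), $\operatorname{Aut}(X)$ cannot be replaced by $\operatorname{Bir}(X)$.*

*(c) For projective manifolds, $\ell$-analytic hyperbolicity modulo a proper analytic subset depends on $\ell$.*

*(d) Measure hyperbolicity, dominability by $\mathbb C^n$ and the Oka property are not birational invariants of projective manifolds.*

*Proof.* Take $X$ as in Theorem B. Part (a) is immediate. For (b), $\operatorname{Bir}(X)$ contains the translations of $A^N$. For (c), entire curves through a general point of $A^N$ lift to $X$, so $J_1=\infty$ on a dense open set. For (d), $A^N$ is Oka and has $J_n\equiv\infty$. On the other hand, rescaling a nondegenerate map $\mathbb C^n\to X$ would contradict Theorem B. So $X$ is not dominable, and hence not Oka. ∎

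Part (a) disproves the conjecture, going back to Kobayashi, that measure hyperbolic projective manifolds are of general type (see [La], [De]). It does so even when a locally uniform bound is required on a dense Zariski open set. Part (c) disproves an expectation stated in [Et, §1].

### What is not proved

Kobayashi's question whether $n$-analytic hyperbolicity alone makes $\operatorname{Aut}(X)$ finite [Et, Conjecture 1.1] is not settled here. Theorem B also does not refute two variants of the general type conjecture. One defines the measure using meromorphic maps [Vo, Conjecture 1]. The other assumes $n$-analytic hyperbolicity everywhere.

This last assumption, present in each of results 1–3, fails for every nontrivial smooth blow-up, even one of general type. Indeed, suppose the centre is locally $\{x_1=\dots=x_r=0\}$ with $r\ge2$. The map $z\mapsto(e^{K(z_1-1)},z_2,\dots,z_n)$ lifts to the blow-up. In the standard chart its Jacobian at $0$ is $Ke^{(r-2)K}$, which is unbounded as $K\to\infty$.

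## 2. Proof of Theorem A

Put $\mathcal G=\operatorname{Aut}(X)$, and let $\Omega$ be the largest open set on which $J_{n-1}$ is locally bounded. It is $\mathcal G$-invariant. Shrinking $\Delta$, we may assume $\Delta=X\setminus\Omega$. In both cases $\mathcal H^{2n-1}(\Delta)=0$, so $\Omega$ is dense and connected.

Restricting a map $F:\mathbb B^n\to X$ to linear hyperplanes gives
$$\|\wedge^{n-1}dF(0)\|\le J_{n-1}(F(0)),\qquad\text{and hence}\qquad J_n\le J_{n-1}^{\,n/(n-1)}. \tag{1}$$

**Lemma 1.** *If $\Phi:\Omega\times\mathbb C\to X$ is holomorphic and $\Phi(x,0)=x$ for all $x$, then $\partial_t\Phi(x,0)=0$ for all $x\in\Omega$.*

*Proof.* Otherwise choose an embedding $\iota:\mathbb B^{n-1}\to\Omega$ with $\iota(0)=x$, transverse to $\partial_t\Phi(x,0)$. The maps $(z',z_n)\mapsto\Phi(\iota(z'),Rz_n)$ with $R\to\infty$ give $J_n(x)=\infty$. This contradicts (1). ∎

**Proposition 2.** *The closure $\mathcal K$ of $\mathcal G$ in $\operatorname{Aut}(\Omega)$, for the compact-open topology, is a compact Lie group acting smoothly on $\Omega$.*

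*Proof.* **A derivative bound.** This step localizes the linear algebra in [Et]. Since $X$ is compact, there are holomorphic maps $\varphi_x:\mathbb B^n\to X$ with $\varphi_x(0)=x$ such that $d\varphi_x(0)$ and its inverse are bounded uniformly in $x\in X$.

Let $K\subset\Omega$ be compact, and let $g\in\mathcal G$ and $x$ satisfy $x,gx\in K$. Let $\sigma_1\ge\dots\ge\sigma_n$ be the singular values of $dg_x$. Applying (1) to $g\circ\varphi_x$ and to $g^{-1}\circ\varphi_{gx}$ gives
$$\sigma_1\cdots\sigma_{n-1}\le C,\qquad(\sigma_2\cdots\sigma_n)^{-1}\le C,$$
where $C$ depends only on $K$. Hence $\sigma_1\le C^2\sigma_n\le C^{2+1/(n-1)}$. So there is $C_K\geq1$ such that
$$x,gx\in K\ \Longrightarrow\ \|dg_x\|\le C_K. \tag{2}$$

**An invariant distance.** Exhaust $\Omega$ by compact sets $K_j\subset\operatorname{int}K_{j+1}$, with $K_0=\emptyset$. Choose a continuous function $\chi>0$ on $\Omega$ with $\chi\le1/C_{K_j}$ on $K_j\setminus K_{j-1}$. For $v\in T_x\Omega$ put
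$$|v|_*=\sup_{g\in\mathcal G}\chi(gx)\,|dg_xv|.$$
This metric is $\mathcal G$-invariant and lower semicontinuous. For $x\in K_i$, treating the cases $gx\in K_i$ and $gx\in K_j\setminus K_{j-1}$ with $j>i$ separately in (2) gives
$$\chi(x)|v|\le|v|_*\le C_{K_i}|v|.$$
The associated length distance therefore induces the topology of $\Omega$.

The isometry group of a connected locally compact metric space is locally compact and acts properly [DW]. The closure of $\mathcal G$ in this group consists of biholomorphisms, so it equals $\mathcal K$.

**Compactness.** The function $J_n$ is lower semicontinuous. Indeed, if $dF(0)$ is invertible, the maps $z\mapsto F(a+(1-|a|)z)$ with $a$ small are centred at all points near $F(0)$. So $\nu=J_n^{-2}dV$ is a Borel measure. It has three properties:

- It is finite, since the maps $\varphi_x$ bound $J_n$ from below.
- It is $\mathcal G$-invariant, since $J_n(gx)=|\det dg_x|\,J_n(x)$.
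- It is positive on nonempty open subsets of $\Omega$, by (1).

Fix a nonempty open set $U\Subset\Omega$. A maximal family of pairwise disjoint translates $g_iU$, with $g_i\in\mathcal G$, is then finite. Every translate $gU$ meets one of them. By properness, $\mathcal K$ is compact.

Finally, a compact group acting effectively by diffeomorphisms on a connected manifold is a Lie group, and the action is smooth ([BM]; [MZ, Chapter V]). ∎

Assume from now on that $\mathcal G$ is infinite. It then contains an infinite abelian subgroup $\mathcal G_0$. This is clear if some element has infinite order. Otherwise $\mathcal G\subset\mathcal K$ is a linear torsion group, and it is virtually abelian by the Jordan–Schur theorem.

The closure of $\mathcal G_0$ in $\mathcal K$ is an infinite compact abelian Lie group, so it contains a circle $S^1$. The action of this circle is the real flow of a holomorphic vector field $\xi\not\equiv0$ on $\Omega$.

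### Case (i)

Holomorphic functions extend across closed sets of zero $\mathcal H^{2n-2}$-measure [Sh]. So $\xi$ extends to the compact manifold $X$. Its flow is then defined for all complex times, contradicting Lemma 1.

### Case (ii)

Now $\xi$ may be singular along $\Delta$, and we extend its flow instead. Step 1 adapts an idea used by Forstnerič [Fo] on Stein manifolds.

The formula $\Phi(x,e^{it})=\exp(t\xi)(x)$ defines a holomorphic map on a neighbourhood of $\Omega\times S^1$ in $\Omega\times\mathbb C^*$. It satisfies
$$\Phi(\Phi(x,\zeta),\zeta')=\Phi(x,\zeta\zeta') \tag{3}$$
for $|\zeta|$ and $|\zeta'|$ close to $1$, locally uniformly in $x$.

**Step 1: $\Phi$ extends to a meromorphic map $\Omega\times\mathbb C^*\dashrightarrow X$.**

Let $b(x)\in(0,\infty]$ be the supremum of the numbers $s$ such that $\Phi$ extends, as a meromorphic map to $X$, to $U\times\{-\varepsilon<\log|\zeta|<s\}$ for some neighbourhood $U$ of $x$ and some $\varepsilon>0$. The function $b$ is lower semicontinuous. The extensions agree on overlaps by the identity theorem. Thus, for a coordinate ball $U\Subset\Omega$ and small $\varepsilon$, the map $\Phi$ is meromorphic on
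$$D_b=\{(x,\zeta):x\in U,\ -\varepsilon<\log|\zeta|<b(x)\}.$$

Let $-\hat b$ be the largest plurisubharmonic minorant of $-b$ on $U$, possibly identically $-\infty$. By Hartogs' theorem on Laurent series in $\zeta$, the envelope of holomorphy of $D_b$ is $D_{\hat b}$.

Ivashkovich [Iv] proved that a meromorphic map from a domain in a Stein manifold to a compact Kähler manifold extends meromorphically to the envelope of holomorphy. Since $\Phi$ is generically a submersion, we can apply this after composing with a bimeromorphic map from $X$ to a Kähler manifold. So $\Phi$ extends to $D_{\hat b}$, and therefore $b=\hat b$.

It follows that $-b$ is a negative plurisubharmonic function on $\Omega$, or is identically $-\infty$. Plurisubharmonic functions that are bounded above extend across closed polar sets [Le]. Since $X$ is compact, $b$ is constant.

For real $\zeta_0>1$ close to $1$, (3) gives
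$$b(x)\ge b(\Phi(x,\zeta_0))+\log\zeta_0 .$$
Hence $b\equiv\infty$. The same argument with $1/\zeta$ in place of $\zeta$ completes Step 1.

**Step 2: $\Phi$ is holomorphic.**

The indeterminacy set $I\subset\Omega\times\mathbb C^*$ is closed, analytic and disjoint from $\Omega\times S^1$. For $g\in\mathcal G_0$ and $\theta\in S^1$ we have
$$\Phi(gx,\zeta)=g\,\Phi(x,\zeta),\qquad\Phi(\theta\cdot x,\zeta)=\Phi(x,\theta\zeta).$$
These identities hold for $|\zeta|=1$, and hence as identities of meromorphic maps.

Each $g\in\mathcal G_0$ is an automorphism of all of $X$. The first identity therefore shows that $I$ is invariant under $(x,\zeta)\mapsto(gx,\zeta)$. Since $I$ is closed and $S^1\subset\overline{\mathcal G_0}$, the set $I$ is invariant under $(x,\zeta)\mapsto(\theta\cdot x,\zeta)$. By the second identity, it is then invariant under $(x,\zeta)\mapsto(x,\theta\zeta)$.

Suppose $(x,\zeta)\in I$. The analytic set $I\cap(\{x\}\times\mathbb C^*)$ contains a circle, so it is all of $\{x\}\times\mathbb C^*$. This is impossible because $(x,1)\notin I$. Thus $I=\emptyset$.

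The map $(x,t)\mapsto\Phi(x,e^{it})$ now contradicts Lemma 1. This proves Theorem A. ∎

## 3. Proof of Theorem B

A holomorphic map from a surface that meets a codimension two submanifold transversally does not lift to the blow-up. We construct finitely many centres that no map with large Jacobian can avoid in this sense. The model for this strategy is the blow-up of $\mathbb C^n$ along an infinite unavoidable set of Rosay and Rudin ([RR]; see [Ku, Appendix A]). Our centres must be periodic, so we use Diophantine approximation instead of their construction.

Write $k\cdot z=\sum k_jz_j$. Dual lattices and Fourier transforms refer to the real pairing $\operatorname{Re}(k\cdot z)$. The letters $c$ and $C$ denote positive constants that may change from line to line.

### 3.1. The abelian threefold

For a real symmetric positive definite $3\times3$ matrix $T$, put $\Gamma=\mathbb Z^3+iT^{-1}\mathbb Z^3$. Then $A=\mathbb C^3/\Gamma$ is an abelian variety, and the dual lattice is $\Gamma^*=\mathbb Z^3+iT\mathbb Z^3$.

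**Lemma 3.** *One can choose $T$ and $c>0$ such that any three $\mathbb Q$-linearly independent vectors $k_1,k_2,k_3\in\Gamma^*$ of norm at most $H$ satisfy*
$$|\det(k_1,k_2,k_3)|\ge cH^{-55}.$$

*Proof.* The determinant equals $f_P(iT)$, where $f_P(S)=\det(P_1+SP_2)$ and $P=\binom{P_1}{P_2}$ is an integer $6\times3$ matrix of rank $3$.

We first check that $f_P$ is a nonzero polynomial on symmetric matrices. The column space $V$ of $P$ has a Lagrangian complement in the standard symplectic space $\mathbb R^6$. This is clear if $V$ is Lagrangian. Otherwise $V=\langle e_1,e_2,f_2\rangle$ in some symplectic basis, and $\langle f_1,e_2+e_3,f_2-f_3\rangle$ is such a complement. The Lagrangians $\{x+Sy=0\}$ with $S$ symmetric are dense among all Lagrangians. So one of them is transverse to $V$, which means that $f_P(S)\ne0$.

Hence the real or the imaginary part of $T\mapsto f_P(iT)$ is a nonzero integer polynomial $p$ of degree at most $3$. Fix a closed ball $K$ in the cone of positive definite matrices. Then $\sup_K|p|\ge c$, independently of $P$. The Remez inequality [BG] gives
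$$\operatorname{vol}\{T\in K:|p(T)|\le\varepsilon\}\le C\,(\varepsilon/\sup\nolimits_K|p|)^{1/3}.$$

There are $O(h^{17})$ matrices $P$ whose largest entry has modulus $h$, and $\sum_h h^{17-55/3}<\infty$. By Borel–Cantelli, almost every $T\in K$ satisfies $|f_P(iT)|\ge h^{-55}$ for all but finitely many $P$. Almost every $T$ also satisfies $f_P(iT)\neq0$ for every $P$. Since $h\le CH$, the lemma follows. ∎

Fix such a $T$. Put $Y=A\times A=\mathbb C^6/L$, where $L=\Gamma\times\Gamma$.

The next lemma is a quantitative Kronecker theorem, proved by the usual Fourier method. It is uniform in the direction $v$.

**Lemma 4.** *For every sufficiently small $\varepsilon>0$ and every unit vector $v\in\mathbb C^6$, there is a real $4$-dimensional subspace $W\subset\mathbb C^6$ such that every point of $W$ lies within $\varepsilon$ of*
$$\{tv:t\in\mathbb C,\ |t|\le\varepsilon^{-814}\}+L.$$

*Proof.* Put $Q=\varepsilon^{-2}$ and $R=Q^{407}=\varepsilon^{-814}$, and let
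$$\mathcal R=\{k\in L^*:|k|\le Q,\ |k\cdot v|\le Q^{-406}\}.$$
All implied constants below are independent of $v$.

We claim that $\mathcal R$ spans a real space of dimension at most $8$. Write $v=(v_1,v_2)\in\mathbb C^3\times\mathbb C^3$. By symmetry we may assume $|v_1|\ge1/2$. Suppose that $\mathcal R$ contains nine independent vectors. In a basis of $\Gamma^*$, their second components form an integer $6\times9$ matrix with entries $O(Q)$. By Cramer's rule, its kernel contains three independent integer vectors of size $O(Q^6)$.

The corresponding combinations of the nine vectors are independent elements $(\kappa_j,0)\in L^*$, $j=1,2,3$, with
$$|\kappa_j|=O(Q^7),\qquad|\kappa_j\cdot v_1|=O(Q^{-400}).$$
Let $\kappa$ be the matrix with rows $\kappa_j$. The identity $(\det\kappa)v_1=\operatorname{adj}(\kappa)\,\kappa v_1$ gives $|\det\kappa|=O(Q^{-386})$. Lemma 3 gives $|\det\kappa|\ge cQ^{-385}$. This is a contradiction for large $Q$, and the claim follows.

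We can therefore choose $W$ of real dimension $4$ with $\operatorname{Re}(k\cdot w)=0$ for all $k\in\mathcal R$ and $w\in W$.

Choose smooth even functions $\phi\ge0$ on $\mathbb C^6$ and $\psi\ge0$ on $\mathbb C$, supported in the unit balls, with integral $1$ and nonnegative Fourier transforms. Convolution squares of even bump functions will do. For $w\in W$, Poisson summation gives
$$\frac{\operatorname{vol}Y}{\varepsilon^{12}}\int_{\mathbb C}\psi(t)\sum_{l\in L}\phi\Big(\frac{Rtv+l-w}{\varepsilon}\Big)\,dt=\sum_{k\in L^*}\hat\phi(\varepsilon k)\,\hat\psi(R\,k\cdot v)\,e^{-2\pi i\operatorname{Re}(k\cdot w)},$$
where $dt$ is area measure. We split the right side into three parts.

- The terms with $k\in\mathcal R$ are nonnegative, and the term $k=0$ equals $1$.
- The terms with $|k|>Q$ contribute $O\big(\sum_{|k|>Q}(\varepsilon|k|)^{-25}\big)=O(\varepsilon^{-25}Q^{-13})=O(\varepsilon)$.
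- There are $O(Q^{12})$ remaining terms. Each has $R|k\cdot v|>Q$, and so is $O(Q^{-13})$.

For small $\varepsilon$ the integral is therefore nonzero. So $|Rtv+l-w|\le\varepsilon$ for some $|t|\le1$ and some $l\in L$. ∎

### 3.2. The manifold $X$

Let $\mathcal T$ be the compact space of triples $(a,W,\Pi)$, where $a\in Y$, $W\subset\mathbb C^6$ is a real $4$-dimensional subspace, and $\Pi\subset\mathbb C^6$ is a complex $2$-dimensional subspace. Say that a smooth codimension two subvariety $Z\subset Y$ is *adapted* to $(a,W,\Pi)$ if there is $w\in W$ with
$$a+w\in Z,\qquad T_{a+w}Z\oplus W=T_{a+w}Z\oplus\Pi=\mathbb C^6 .$$
By the implicit function theorem, $Z$ is then adapted to all nearby triples, with $w$ depending continuously on the triple.

**Lemma 5.** *There are finitely many smooth codimension two subvarieties $Z_i\subset Y$ such that, for each triple in $\mathcal T$, some $Z_i$ is adapted to it.*

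*Proof.* By compactness it suffices to treat one triple $(a,W,\Pi)$. Write $W=W_0\oplus W_1$, where $W_0=W\cap iW$ has complex dimension $r$. A complex basis of $W_0$ together with a real basis of $W_1$ is $\mathbb C$-linearly independent. Since $\dim_{\mathbb R}W_1=4-2r$, some complex linear map $\mathbb C^6\to\mathbb C^r\times\mathbb C^{2-r}$ sends $W_0$ and $W_1$ bijectively onto the two factors.

Injectivity on $W$ is the nonvanishing of a real polynomial in the entries of the map. So a generic complex linear map $\mathbb C^6\to\mathbb C^2$ is injective on both $W$ and $\Pi$. Let $E$ be its kernel. By Bertini's theorem, two sufficiently ample divisors can be chosen to cut out a smooth $Z$ through $a$ with $T_aZ=E$. This $Z$ is adapted, with $w=0$. ∎

Let $\pi:A^N\to Y$ range over the projections onto pairs of factors. By Hironaka's theorem there is a composition $\mu:X\to A^N$ of blow-ups with smooth centres such that every ideal $(\pi\mu)^{-1}\mathcal I_{Z_i}\cdot\mathcal O_X$ is locally principal. This is our manifold $X$. It has the following property.

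> $(*)$ If $F$ is a holomorphic map from a smooth complex surface to $X$, then $\pi\circ\mu\circ F$ has no point of transverse intersection with any $Z_i$.

Indeed, at such a point $\mathcal I_{Z_i}$ would pull back to the maximal ideal, which is not principal.

### 3.3. A reparametrization lemma

Write $\sigma_1\ge\sigma_2\ge\cdots$ for singular values. We need to control $dF$ and $\wedge^2dF$ on the same ball, without letting $\sigma_2$ become too small.

**Lemma 6.** *Let $\ell\ge3$, and let $F_j:\mathbb B^\ell\to\mathbb C^n$ be holomorphic maps with $\|\wedge^\ell dF_j(0)\|\to\infty$. For large $j$ there are complex affine maps $\alpha_j:\mathbb B^\ell\to\mathbb B^\ell$ such that $G_j=F_j\circ\alpha_j$ satisfies*
$$\sigma_1(dG_j(0))\to\infty,\qquad\sigma_2(dG_j(0))\ge\sigma_1(dG_j(0))^{-3/(\ell-1)},$$
$$\sup_{\mathbb B^\ell}\|\wedge^kdG_j\|\le2\,\|\wedge^kdG_j(0)\|\qquad(k=1,2).$$

*Proof.* We drop the index $j$, which is taken large. Constants depend only on $\ell$. Replacing $F(z)$ by $F(z/2)$, we may assume that $F$ is holomorphic near the closed ball. The functions
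$$u_k=\log^+\|\wedge^kdF\|\quad(k=1,2),\qquad h=\log\|\wedge^\ell dF\|$$
are plurisubharmonic. They satisfy $0\le u_2\le2u_1$, $h\le\ell u_1$ and $h(0)\to\infty$.

**Choice of a radius.** Let $m(r)=\max_{|z|\le r}u_1$. Choose $r\in[0,1)$ maximizing $(1-r)^{4\ell}m(r)$, and put $d=1-r$ and $m=m(r)$. Then $d^{4\ell}m\ge u_1(0)\to\infty$. Hence $m\to\infty$ and $d\ge m^{-1/(4\ell)}$. By maximality,
$$0\le u_k\le Cm\quad\text{on }\{|z|\le r+3d/4\}. \tag{4}$$

**Points with large derivative.** The ball $D=\{|z|<r+d/4\}$ contains a ball of radius $d/4$ centred at a point where $u_1=m$. The submean inequality gives $\int_Du_1\ge cd^{2\ell}m\ge c\sqrt m$. It also gives $\int_Dh\ge0$. On the other hand, $h+u_1\le Cm$ on $D$. So, for a small constant $c_1>0$, the set
$$E=\{z\in D:h(z)+u_1(z)\ge c_1\sqrt m\}$$
has volume at least $c/\sqrt m$.

**Points with small oscillation.** Put $s=m^{-2}$ and $\rho=m^{-4}$, so that $s+\rho<d/2$. Let $u$ be $u_1$ or $u_2$, and let $\bar u(z)$ be its average over the ball $B(z,s)$. For $z\in D$ and $|z'-z|\le\rho$, the submean inequality and (4) give
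$$u(z')\le\bar u(z')\le\bar u(z)+Cm\rho/s .$$
Fubini's theorem and (4) give $\int_D\bar u\le\int_Du+Cms$. Therefore
$$\int_D\Big(\sup_{B(z,\rho)}u-u(z)\Big)\,dV(z)\le Cm(\rho/s+s)\le C/m .$$
The integrand is nonnegative, so it exceeds $\log2$ only on a set of volume $O(1/m)$. Since $\operatorname{vol}E\ge c/\sqrt m$, there is $z_0\in E$ with
$$u_k\le u_k(z_0)+\log2\quad\text{on }B(z_0,\rho),\qquad k=1,2. \tag{5}$$

**Conclusion.** Let $\sigma_i$ be the singular values of $dF(z_0)$. Since $(\ell+1)u_1(z_0)\ge c_1\sqrt m$, we have $\sigma_1\ge e^{c\sqrt m}$. Since $h(z_0)+u_1(z_0)\ge0$, we have $\sigma_1^2\sigma_2^{\ell-1}\ge1$. Thus $\sigma_2\ge\sigma_1^{-2/(\ell-1)}$, and in particular $\sigma_1\sigma_2\ge1$. So $u_k(z_0)=\log\|\wedge^kdF(z_0)\|$ for $k=1,2$.

Take $G(z)=F(z_0+\rho z)$. The last assertion of the lemma follows from (5). The first two hold because the singular values are multiplied by $\rho=m^{-4}=\sigma_1^{-o(1)}$. ∎

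### 3.4. End of the proof

Suppose that the bound in Theorem B fails for some $\ell\ge20000$. Then there is a sequence of maps $\mathbb B^\ell\to X$ whose compositions with $\mu$ lift to maps $F_j:\mathbb B^\ell\to\mathbb C^n$ as in Lemma 6. Let $G_j$ be the maps given by that lemma. Put $\eta=1/5000$, so that $\eta>3/(\ell-1)$. Constants below are independent of $j$, and we omit $j$ where convenient.

**Step 1: reduction to a surface in $Y$.** Choose a $2\times2$ minor of $dG(0)$ of maximal modulus. Its modulus is at least $c\sigma_1\sigma_2$, where the $\sigma_i$ are the singular values of $dG(0)$. Restrict $G$ to the corresponding coordinate $2$-plane of the source. Then compose with the linear lift of a projection $\pi$ that retains the two corresponding target coordinates.

We obtain a map $\mathbb B^2\to\mathbb C^6$, again called $G$. The induced map to $Y$ factors through $\pi\circ\mu$, so $(*)$ applies to it. Its singular values $M\ge\lambda$ at $0$ satisfy $M\le\sigma_1$, $\lambda\le\sigma_2$ and $M\lambda\ge c\sigma_1\sigma_2$. Hence $M\ge c\sigma_1$ and $\lambda\ge c\sigma_2$. For large $j$ we therefore have
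$$M\to\infty,\qquad\lambda\ge M^{-\eta},\qquad\sup\|dG\|\le CM,\qquad\sup\|\wedge^2dG\|\le CM\lambda. \tag{6}$$

**Step 2: straightening.** After a unitary change of coordinates in the source,
$$\partial_1G(0)=Mv,\qquad\partial_2G(0)=\lambda v',$$
with $v,v'$ orthonormal. After a translation by an element of $L$, the point $a=G(0)$ stays in a bounded set.

Consider the map $z\mapsto(\langle G(z)-a,v\rangle/M,\ z_2)$, where $\langle\cdot,\cdot\rangle$ is the Hermitian product. It fixes $0$, its differential at $0$ is the identity, and its differential is bounded by $C$. By the Cauchy estimates and the inverse function theorem, it has a local inverse with uniformly bounded differential on a bidisc of fixed radius. Let $H(x,y)$ be the composition of $G$ with this inverse.

We have $\langle H-a,v\rangle=Mx$. Hence $\langle\partial_xH,v\rangle=M$ and $\langle\partial_yH,v\rangle=0$. Contracting $\partial_xH\wedge\partial_yH$ with $\langle\cdot,v\rangle$ and using (6), we get
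$$M|\partial_yH|\le|\partial_xH\wedge\partial_yH|\le CM\lambda .$$
So $|\partial_yH|\le C\lambda$, while $|\partial_xH|\le CM$. On a smaller fixed bidisc, the Cauchy estimates give
$$H(x,0)=a+Mxv+O(M|x|^2),\qquad\partial_yH=\lambda v'+O\big(\lambda(|x|+|y|)\big).$$
Integrating in $y$, we obtain
$$H\Big(\frac tM,\frac s\lambda\Big)=a+tv+sv'+O\Big(\frac{|t|^2}M+\frac{|s||t|}M+\frac{|s|^2}\lambda\Big).$$

Now put
$$\delta=M^{-2\eta},\qquad\varepsilon=M^{-3\eta},\qquad R=\varepsilon^{-814}=M^{2442\eta}.$$
Then $R^2/M=M^{-116\eta}=o(\delta)$, $R/M\to0$ and $\delta/\lambda\le M^{-\eta}\to0$. So for $|t|\le R+1$ and $|s|\le\delta$, the point $(t/M,s/\lambda)$ lies in the bidisc, and uniformly
$$H(t/M,s/\lambda)=a+tv+sv'+o(\delta). \tag{7}$$

**Step 3: a transverse intersection.** Let $W_j$ be the subspace given by Lemma 4 for $v_j$ and $\varepsilon_j$. Pass to a subsequence along which $a_j,v_j,v_j',W_j$ converge, with limits $a_\infty,v_\infty,v'_\infty,W_\infty$. Put $\Pi=\mathbb Cv_\infty+\mathbb Cv'_\infty$.

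By Lemma 5, some $Z_i$ is adapted to $(a_\infty,W_\infty,\Pi)$. Let $\tilde Z\subset\mathbb C^6$ be its preimage. For large $j$ there are $w_j\in W_j$ such that the points $q_j=a_j+w_j$ lie on $\tilde Z$ and converge to a point $q$ with $T_q\tilde Z\oplus\Pi=\mathbb C^6$.

Lemma 4 gives $|t_j|\le R_j$ and $l_j\in L$ with
$$|t_jv_j+l_j-w_j|\le\varepsilon_j=o(\delta_j).$$
By (7), uniformly for $(t,s)$ in the unit bidisc,
$$\tilde H_j(t,s):=H_j\Big(\frac{t_j+\delta_jt}{M_j},\frac{\delta_js}{\lambda_j}\Big)+l_j=q_j+\delta_j(tv_j+sv'_j)+o(\delta_j).$$

Let $f=(f_1,f_2)$ be a submersion defining $\tilde Z$ near $q$. Since $f(q_j)=0$, the holomorphic maps $\delta_j^{-1}f\circ\tilde H_j$ converge uniformly on the unit bidisc to the invertible linear map
$$(t,s)\mapsto df_q(tv_\infty+sv'_\infty).$$
For large $j$ they therefore have a zero at which their differential is invertible. At this point $\tilde H_j$ meets $\tilde Z$ transversally. But the map to $Y$ induced by $\tilde H_j$ factors through $\pi\circ\mu$. This contradicts $(*)$ and proves Theorem B. ∎
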